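\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{rem}{Remark}[section]
\newcommand{\Z}{{\bf Z}}
\newcommand{\Q}{{\bf Q}}
\newcommand{\R}{{\bf R}}
\newcommand{\HP}{{\bf H}P}
\newcommand{\GW}{\mathrm{GW}}

\title[A problem of Besse on Zoll manifolds]{Holomorphic spheres, higher torsion and a problem of Besse on Zoll manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Holomorphic spheres and higher Franz--Reidemeister torsion are used to determine the first Pontrjagin class of a Zoll manifold modelled on a quaternionic projective space. Together with a theorem of Kramer and Stolz, this shows that every Zoll manifold with the cohomology ring of $\HP^2$ is diffeomorphic to $\HP^2$. Thus no exotic Eells--Kuiper quaternionic projective plane has a Zoll metric. We also prove that every Zoll manifold modelled on $\HP^m$ or on the Cayley plane has the canonical volume.
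\end{abstract}

\section{Introduction}

The known manifolds all of whose geodesics are simple, closed and of one length are all diffeomorphic to compact symmetric spaces of rank one. In this paper we prove that there is no other example with the cohomology of the quaternionic projective plane.

A Riemannian metric on a closed manifold $M$ is an $SC^p$ \emph{structure} if the geodesics through the point $p$ are simple closed curves of a common length. It is a \emph{Zoll metric} (an $SC$ metric in \cite{Be}) if this holds at every point. By the Bott--Samelson theorem \cite[7.23]{Be}, a Zoll manifold has the integral cohomology ring of a compact symmetric space of rank one, called its \emph{model}. Besse \cite[7.72]{Be} asked: \emph{is every Zoll manifold diffeomorphic to its model?} For the quaternionic and Cayley models, even the homotopy type has remained unknown; see \cite[Section 3]{COS} for a recent account.

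The question cannot be settled by looking at one point. B\'erard-Bergery \cite{BB} found an $SC^p$ structure on an exotic sphere. Tang and Zhang \cite{TZ} used $\eta$-invariants to find one on every Eells--Kuiper quaternionic projective plane. Recall from \cite{EK} that these planes are obtained by attaching an $8$-disk to one of Milnor's $4$-disk bundles over $S^4$. They have the cohomology ring $\Z[u]/(u^3)$ of $\HP^2$, and
$$p_1=\pm2(2k-1)u,\qquad k(k-1)\equiv0\ \ {\rm mod}\ 56. \eqno(1.1)$$
The values $k=0,1$ give $\HP^2$. The others give infinitely many exotic planes, infinitely many of which are homotopy equivalent to $\HP^2$.

Earlier rigidity results concern Blaschke manifolds, that is, manifolds whose injectivity radius equals their diameter. Gluck, Warner and Yang \cite{GWY} determined the topological type of those modelled on projective planes, and Kramer and Stolz \cite{KS} their smooth type. A proof that all Blaschke manifolds are symmetric is given in the recent preprint \cite{O}. The Blaschke condition makes each cut locus a submanifold, and the geodesics reaching it form a great sphere fibration. Neither fact is available for a Zoll metric.

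Our main result answers Besse's question for the model $\HP^2$.

\begin{thm}
\emph{A Zoll manifold with the integral cohomology ring of $\HP^2$ is diffeomorphic to $\HP^2$.}
\end{thm}

\begin{cor}
\emph{No exotic Eells--Kuiper quaternionic projective plane admits a Zoll metric.}
\end{cor}

Theorem 1.1 will be deduced from a result valid in every quaternionic dimension.

\begin{thm}
\emph{Let $M$ be a Zoll manifold modelled on $\HP^m$, $m\ge2$. Then $p_1(M)=2(m-1)u$ for a generator $u$ of $H^4(M;\Z)$, as for $\HP^m$. Moreover, the complement of a point in $M$ is homotopy equivalent to $\HP^{m-1}$.}
\end{thm}

The method also determines the volume. For spheres this was done by Weinstein \cite{W} and Yang \cite{Y}. For Blaschke manifolds modelled on projective planes, see Reznikov \cite{Re}.

\begin{thm}
\emph{A Zoll manifold modelled on $\HP^m$, $m\geq 2$, or on the Cayley plane has the same volume as its model, when the closed geodesics of both have the same length.}
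\end{thm}

\begin{rem}
We do not determine the diffeomorphism type for the models $\HP^m$, $m\ge3$, or for the Cayley plane. Nor do we treat metrics whose closed geodesics have self-intersections or different lengths.
\end{rem}

The paper is arranged as follows. Section 2 reduces Theorems 1.1 and 1.2 to two formulas for the negative bundle of the closed geodesics. In Section 3 we compute the cohomology ring of a compactification of $T^*M$, up to two integers. In Section 4 these integers are found by means of holomorphic spheres, which gives the first formula and Theorem 1.3. Section 5 proves the second formula by means of higher torsion.

\section{Theorem 1.1 and the negative bundle}

From now on $M$ is a Zoll manifold whose prime closed geodesics have length $1$, and
$$H^*(M;\Z)=\Z[u]/(u^{m+1}),\qquad \deg u=a,\qquad n=\dim M=am .$$
Here either $a=4$ and $m\ge2$, or $a=8$ and $m=2$. By \cite[7.23]{Be}, $M$ is simply connected, and a geodesic has $a-1$ conjugate points in $(0,1)$, counted with multiplicity. Let $Y$ be the unit tangent bundle. The geodesic flow is a free action of $S^1=\R/\Z$ on $Y$, and $G=Y/S^1$ is the simply connected manifold of oriented geodesics.

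Let $\Lambda$ be the space of free $H^1$ loops in $M$, with the energy $E(\gamma)=\int_0^1|\dot\gamma|^2$ (cf. \cite{Kl}). All normal Jacobi fields are periodic. So $E$ is a Morse--Bott function, whose critical manifolds are $M$ and one copy of $Y$ for each iterate. A periodic vector field along a closed geodesic is the sum of a field vanishing at $t=0$ and a periodic Jacobi field, and the latter lies in the null space of the index form $I$. Hence the index in $\Lambda$ equals the index with fixed end points. It is $a-1$ for prime geodesics and exceeds $a$ for their iterates.

The negative eigenspaces along the prime geodesics form an $S^1$-equivariant bundle over $Y$. It descends to an oriented vector bundle
$$N\longrightarrow G,\qquad {\rm rk}\,N=a-1 .$$
We use the same letter for its pull-back to $Y$.

The set $\{E<1\}$ retracts $S^1$-equivariantly onto $M$. Let $u^\flat\in H^{a-1}(\Lambda,M;\Z)$ be obtained by integrating the pull-back of $u$ to $\Lambda\times S^1$ over the circle. Since $M$ is $(a-1)$-connected, we have
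$$H^{a-1}(\Lambda,\{E<1\};\Z)=H^{a-1}(\Lambda,M;\Z)=H^{a-1}(\Omega M;\Z)=\Z\,u^\flat .$$
By Morse theory this group is also generated by the Thom class of $N$. A \emph{descending disk} will mean a small smooth $(a-1)$-disk $B$ in $\Lambda$ on which $E$ has a nondegenerate maximum at a prime closed geodesic. For such a disk we conclude that
$$\langle u^\flat,[B,\partial B]\rangle=\pm1. \eqno(2.1)$$

When $a=4$ we identify $H^4(Y;\Z)$ with $H^4(M;\Z)=\Z u$. We shall prove the following two formulas in this group.

\begin{thm}
\emph{If $a=4$, then $p_1(N)=\pm4u$.}
\end{thm}

\begin{thm}
\emph{If $a=4$, then $2p_1(M)=(m-1)\,p_1(N)$.}
\end{thm}

They give $p_1(M)=\pm2(m-1)u$. Next, $H^2(Y;\Z_2)=0$, so $N$ is spin over $Y$. It is therefore the adjoint bundle of a quaternionic line bundle, whose second Chern class $-p_1(N)/4$ is a generator. Pull this line bundle back to $M\setminus\{{\rm pt}\}$ by a unit vector field. The classifying map can be deformed into $\HP^{m-1}$, and it then induces an isomorphism of integral cohomology rings. So it is a homotopy equivalence, and Theorem 1.2 follows.

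Kramer and Stolz \cite{KS} proved that a closed simply connected smooth $8$-manifold with the cohomology ring of $\HP^2$, oriented to have signature $1$, is determined up to diffeomorphism by the number $p_1^2[M]$. For $m=2$, Theorem 1.2 gives $p_1^2[M]=4=p_1^2[\HP^2]$. This proves Theorem 1.1, and hence Corollary 1.1.

\section{The cohomology ring of the symplectic cut}

Identify $T^*M$ with $TM$. Let $\lambda=p\,dq$ be the Liouville form and let $r=|p|$. Away from $M$, the function $r$ generates the geodesic circle action. Let $(X,\omega)$ be the symplectic cut \cite{Le} at $r=1$: it is obtained from $\{r\le1\}$ by collapsing the orbits on the boundary. Its use for periodic geodesic flows goes back at least to Audin \cite{Au}.

The closed $2n$-manifold $X$ contains $M$ as a Lagrangian submanifold, and $G$ as a symplectic submanifold of codimension two. The projection $\pi:X\setminus M\to G$ is a disk bundle. The closure of its fiber over a geodesic $c$ is the disk
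$$D_c=\{\,r\dot c(t)\ :\ 0\le r\le1,\ t\in S^1\},$$
with the circle $r=1$ collapsed to the point $c\in G$. This disk has area $1$. Let $x\in H^2(X;\Z)$ be the class dual to $G$. Then $[\omega]=x$, so that
$$\int_Xx^n=n!\,{\rm vol}(B^n)\,{\rm vol}(M). \eqno(3.1)$$
Here $B^n$ is the Euclidean unit ball. Cohomology has rational coefficients unless otherwise indicated.

The Euler number of $M$ is $m+1$. Hence $Y$ has no odd integral cohomology below degree $n+a-1$, and its even integral cohomology is $\Z[u]/((m+1)u^m,u^{m+1})$. The Gysin sequence of $Y\to G$ and Poincar\'e duality now give
$$H^{\rm odd}(G)=0,\qquad H^*(G)/(x)=\Q[u]/(u^m), \eqno(3.2)$$
and show that multiplication by $x$ is injective on $H^i(G)$ for $i\le n+a-4$. The Thom isomorphism $H^{*-2}(G)\cong H^*(X,M)$, which we write as $w\mapsto xw$, yields the exact sequence
$$0\longrightarrow H^{*-2}(G)\longrightarrow H^*(X)\longrightarrow H^*(M)\longrightarrow0. \eqno(3.3)$$
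In degrees less than $n$ the same arguments work over $\Z$. Choose $b'\in H^a(X;\Z)$ restricting to $u$. Then $x$ and $b'$ generate $H^*(X)$ and $H^*(G)$, and their monomials of degree less than $n$ form a basis of $H^{<n}(G;\Z)$.

To find the relations we construct a family of $2$-spheres in $X$. Let $F\to G$ be the sphere bundle of $N$, with fiber $S^{a-2}$, and let $\widetilde F$ be its pull-back to $Y$. Push the closed geodesics slightly in the negative directions, and then retract $\{E<1\}$ equivariantly onto $M$. This deforms the map $\widetilde F\to Y\subset\Lambda$ into an $S^1$-invariant map to the constant loops, that is, into a map $\rho:F\to M$.

Thus each point of $F$ over $c$ determines a contraction of $c$ in $M$. Gluing this contraction to $D_c$, we obtain a map
$$f:P=\widetilde F\times_{S^1}S^2\longrightarrow X .$$
The $S^2$-bundle $P\to F$ has two sections $\sigma_0$ and $\sigma_\infty$. On $\sigma_0$ the map $f$ is $\rho$. On $\sigma_\infty=f^{-1}(G)$ it is the projection to $G$, and there $f$ is an isomorphism on normal disks. Put $\tilde x=f^*x$. Multiplication by $\tilde x$ identifies $H^{*-2}(F;\Z)$ with the kernel of restriction from $P$ to $\sigma_0$, and
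$$f^*(xw)=\tilde x\,w\qquad\text{for } w\in H^*(G). \eqno(3.4)$$
In particular,
$$\rho^*u=f^*b'+\tilde xz'\qquad\text{for a unique } z'\in H^{a-2}(F;\Z).$$

The class $z'$ has degree $\pm1$ on the fibers of $F\to G$. Indeed, up to sign this degree is the value of $b'$ on the image of the part $S^{a-2}\times S^2$ of $P$ lying over $c$. The half of this cycle mapping to $D_c$ can be replaced by $D^{a-1}\times S^1$ mapping to the curve $c$, since $D_c$ is contractible. The cycle then lies in $M$, and is swept out by a descending disk followed by the retraction. So the assertion is (2.1).

Put $j=a/2$. By the Leray--Hirsch theorem, $1$ and $z'$ form a basis of $H^*(F;\Z)$ over $H^*(G;\Z)$. Hence there are integers $s,\kappa,s'$ with
$$z'^2=s\,x^{j-1}z'+\kappa\,x^{j-2}b'+s'x^{2j-2}.$$
Set $z=z'-\frac s2x^{j-1}$ and $b=b'+\frac s2x^j$. Then
$$\rho^*u=f^*b+\tilde xz,\qquad z^2=\theta:=\kappa\,x^{j-2}b+\frac\beta4\,x^{2j-2}, \eqno(3.5)$$
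where $\beta=s^2+4s'-2\kappa s$. Note that
$$\kappa,\beta\in\Z,\qquad \beta\equiv s\ \ {\rm mod}\ 2. \eqno(3.6)$$
The vertical Euler class of $F\to G$ has degree $2$ on the fibers, and its square is $p_{j-1}(N)$. Since this square comes from $G$, the Euler class must be $\pm2z$. Thus
$$p_{j-1}(N)=4\theta. \eqno(3.7)$$

Regard $\theta$ as a polynomial in $x$ and $b$. Define $g,h\in\Q[x,b]$, of degrees $n+a$ and $n$, by
$$(b\pm xz)^{m+1}=g\pm xzh\quad\text{in }\ \Q[x,b,z]/(z^2-\theta). \eqno(3.8)$$
Modulo $x$ we have $g=b^{m+1}$ and $h=(m+1)b^m$.

\begin{prop}
\emph{In $H^*(X)$ one has $xh=g=0$, and these generate all relations between $x$ and $b$ of degree at most $n+a$. Moreover, $\pm h$ is dual to $M$, so that}
$$\int_Xb^mh=\pm1. \eqno(3.9)$$
\end{prop}

\begin{proof}
By (3.4) and (3.5), $(\tilde xz)^2=f^*(x^2\theta)$. Therefore
$$0=\rho^*u^{m+1}=(f^*b+\tilde xz)^{m+1}=f^*g+z\,f^*(xh).$$
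By (3.3), the class $g$ equals $xw$ for some $w\in H^*(G)$. So $\tilde x(w+zh)=0$, and hence $w+zh=0$ in $H^*(F)$. As $1,z$ is a basis, $w=0$ and $h|_G=0$. This proves the two relations.

The kernel of $H^n(X)\to H^n(G)$ is spanned by the class dual to $M$, which restricts to $\pm(m+1)u^m$ on $M$. So this class is $\pm h$.

Finally, consider a relation of degree at most $n+a$. After subtracting a multiple of $g$, it has the form $xq$. By (3.3), $q$ vanishes on $G$. By (3.2) we may subtract a multiple of $h$ from $q$ to make it divisible by $x$. The quotient has degree at most $n+a-4$, so it again vanishes on $G$. By induction on the degree, $q\in(h)$.
\end{proof}

\section{A proof of Theorems 2.1 and 1.3}

In this section we determine $\kappa$ and $\beta$. We first show that a certain Gromov--Witten invariant of $X$ is nonzero. We then show that this forces a differential identity between the polynomials $g$ and $h$.

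Since $M$ is $3$-connected, $\pi_2(X)=\pi_2(X,M)$ is infinite cyclic. Let $A$ be the generator of area $1$, which is represented by $D_c$. On $X\setminus(M\cup G)$ put $\alpha=\lambda/r$ and $\xi=\ker\alpha\cap\ker dr$. Then
$$\omega=dr\wedge\alpha+r\,d\alpha,\qquad d\alpha=\pi^*\omega_G,$$
where $\omega_G=\omega|_G$. Choose a compatible almost complex structure $J$ on $X$ which preserves $\xi$ and the tangent planes of the disks $D_c$. Near $M$ we take for $J$ the Levi-Civita structure, which sends a vertical vector to the corresponding horizontal one. Then $G$ and the disks $D_c$ are holomorphic, and $\pi^*\omega_G$ is nonnegative on complex lines. The boundary of $D_c$ is $c$ traversed backwards.

The space $T_cG$ consists of the normal Jacobi fields along $c$, and $\omega_G(Z,W)=\langle Z',W\rangle-\langle W',Z\rangle$. A vector of $\xi$ at $r\dot c(t)$, with horizontal part $w$ and vertical part $k$, is sent by $d\pi$ to the Jacobi field with
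$$Z(t)=w,\qquad Z'(t)=k/r. \eqno(4.1)$$
So $d\pi$ trivializes the normal bundle of $D_c$, and turns the boundary condition into the loop of Lagrangian subspaces $\{Z'(t)=0\}$. This loop is homotopic to the loop $\{Z(t)=0\}$. When $t$ decreases, the Maslov index of the latter is the number $(a-1)+(n-1)$ of conjugate points in $(0,1]$. Adding $2$ for the tangent bundle, we find that $D_c$ has Maslov index $n+a$. Thus $X$ and $M$ are monotone, and $2c_1(A)=n+a$.

Fix $c\in G$. Let $\mathcal D(J)$ be the space of $J$-holomorphic disks $v:(D,\partial D)\to(X,M)$ of class $A$ with $v(0)=c$, modulo rotation. Its expected dimension is $a-1$. Let $\ell(v)$ be the length of the boundary of $v$. The next lemma is a version of the comparison between area and length used in \cite{AS,CL}.

\begin{lem}
\emph{One has $\ell\le1$ on $\mathcal D(J)$, with equality only at $D_c$. The disk $D_c$ is a regular point of $\mathcal D(J)$, and the Hessian of $\ell$ there is negative definite.}
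\end{lem}

\begin{proof}
Let $A_\varepsilon$ be the area of the part of $v$ where $r\le\varepsilon$. The form $(r-1)\alpha$ extends smoothly over $G$, and is a primitive of $\omega-\pi^*\omega_G$. Also $\lambda$ vanishes on $M$. So for a regular value $\varepsilon$, Stokes' theorem gives
$$\int_{\{r\ge\varepsilon\}}v^*\pi^*\omega_G=1-A_\varepsilon/\varepsilon .$$
Let $(\varsigma,t)$ be conformal coordinates near the boundary $\{\varsigma=0\}$, and let $\gamma$ be the boundary loop. Where $\dot\gamma\neq0$, we have $r=\varsigma|\dot\gamma|+O(\varsigma^2)$, and the area density is $|\dot\gamma|^2+O(\varsigma)$. Hence $\liminf A_\varepsilon/\varepsilon\ge\ell(v)$, and $\ell(v)\le1$.

If equality holds, then $\pi\circ v$ is locally constant. The component of $v^{-1}(X\setminus M)$ containing $0$ then covers the interior of $D_c$ and uses up all the area. So $v=D_c$.

The tangential part of the linearized equation at $D_c$ is regular, and accounts only for reparametrizations. The normal part, with the condition of vanishing at $0$, has index
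$$(n-1)+(n+a-2)-2(n-1)=a-1 .$$
Take a nonzero element of its kernel, with horizontal and vertical parts $w$ and $k$. Applying $d\pi$ gives a map $Z:D\to T_cG$ with $Z(0)=0$. On the interior of $D$, its differential is complex linear for a varying complex structure compatible with $\omega_G$. Hence $\int_DZ^*\omega_G>0$.

On the boundary $k=0$, and the Cauchy--Riemann equation gives $\partial_rk=w'$. By (4.1), $Z$ is smooth up to the boundary, where $Z_t$ is the Jacobi field with value $w(t)$ and derivative $w'(t)$ at time $t$. Therefore $\partial_tZ_t$ has value $0$ and derivative $w''+R(w,\dot c)\dot c$ at time $t$. Since the boundary is oriented by $-dt$,
$$0<2\int_DZ^*\omega_G=\int_0^1\langle w''+R(w,\dot c)\dot c,w\rangle\,dt=-I(w,w).$$
So the kernel injects into a negative subspace of $I$, and has dimension at most $a-1$. The operator is thus onto. The Hessian of $\ell$ on its kernel is $I(w,w)$, which is negative.
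\end{proof}

\begin{lem}
\emph{The genus zero invariant $\GW_A([M],[{\rm pt}],b)$ is nonzero.}
\end{lem}

\begin{proof}
We use the following results of Biran and Cornea \cite[Theorem A]{BC}, with $\Z_2$ coefficients. The quantum homology $QH(M)$ of the monotone Lagrangian $M$ is a module over $QH(X)$, and the quantum inclusion $i_M:QH(M)\to QH(X)$ is a module map. Here the minimal Maslov number $n+a$ exceeds $n+1$, so that $QH(M)=H_*(M;\Z_2)[T^{\pm1}]$, with $\deg T=-(n+a)$.

Let $y\in H_{n-a}(M;\Z_2)$ be dual to $u$. For degree reasons $i_M[M]=[M]$, and the class dual to $b'$ sends $[M]$ to $y$. By the definition of $i_M$,
$$i_M(y)=y+\nu\,[X]\,T .$$
Here $\nu$ is the number modulo $2$ of disks of class $A$ sending $0$ to a given point and $1$ to a generic cycle representing $y$. The module property says that
$$\GW_A([M],[{\rm pt}],b')\equiv\nu\ \ {\rm mod}\ 2 .$$

To compute $\nu$ we use the point $c$, and a generic small perturbation $J'$ of $J$ supported away from $G$. Disks and spheres of class $A$ have minimal area, so they are simple (see \cite{La} for disks). Those which meet $M$ are therefore regular for $J'$. By minimality again, a sequence in $\mathcal D(J')$ can degenerate only to a sphere attached to a constant disk. In that case its boundary loops shrink to a point. These points form a set of dimension at most $a-2$, which misses the cycle $y$.

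Each disk meets $G$ only at $0$, and transversally, so we can fix the rotation by its normal derivative at $0$. Reparametrize the boundary loops proportionally to arc length. This operation is continuous and homotopic to the identity \cite{An}, and after it $E=\ell^2$. In this way $\mathcal D(J')$ defines a class in $H_{a-1}(\Lambda,M;\Z_2)$, and $\nu$ is the value of $u^\flat$ on this class.

By Lemma 4.1, a small ball around $D_c$ in $\mathcal D(J)$ gives a descending disk. By Lemma 4.1 and compactness, $\ell$ is bounded away from $1$ outside this ball. If $J'$ is close to $J$, the ball persists in $\mathcal D(J')$, and all the other disks still have $\ell<1$. So $\mathcal D(J')$ represents the class of a descending disk in $H_{a-1}(\Lambda,\{E<1\};\Z_2)$. By (2.1), $\nu=1$.

Finally, quantum products of total degree less than $n+a$ are classical. Hence $x*h=xh=0$, and $x^j$ is the $j$-th quantum power of $x$. So $x^j*h=0$, which means that replacing $b'$ by $b$ does not change the invariant.
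\end{proof}

The following identity says that the relations of $H^*(X)$ can be chosen as the partial derivatives of one polynomial. For Grassmannians this is a familiar fact \cite{Ge}.

\begin{prop}
\emph{There is $\mu\in\Q$ such that the following holds in the polynomial ring $\Q[x,b]$:}
$$\partial_x(xh)-\partial_bg=\mu\,x^j\,\partial_bh. \eqno(4.2)$$
\end{prop}

\begin{proof}
For a generic almost complex structure, the unparametrized holomorphic spheres of class $A$ form a closed oriented manifold $\mathcal L$ of dimension $3n+a-6$ (cf. \cite{MS}). The universal curve $\mathcal C\to\mathcal L$ is an $S^2$-bundle, with an evaluation map ${\rm ev}:\mathcal C\to X$. The class ${\rm ev}^*x$ has degree $1$ on the fibers. Hence
$${\rm ev}^*b=\zeta_0+\zeta\,{\rm ev}^*x,\qquad \zeta_0\in H^a(\mathcal L),\quad \zeta\in H^{a-2}(\mathcal L).$$
Let $\Gamma_i\in H^*(X\times X)$ be the push-forward of $\zeta^i$ under the evaluation map of $\mathcal C\times_{\mathcal L}\mathcal C$. Its degree is $n+(i-1)(a-2)$. Use the subscripts $1,2$ for classes coming from the two factors of $X\times X$. On $\mathcal C\times_{\mathcal L}\mathcal C$ we have $b_1-b_2=\zeta(x_1-x_2)$, and therefore
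$$(b_1-b_2)\Gamma_i=(x_1-x_2)\Gamma_{i+1}.$$

Represent $\Gamma_0,\Gamma_1,\Gamma_2$ by homogeneous polynomials in $x_1,b_1,x_2,b_2$. The cases $i=0,1$ are relations of degrees $n+2$ and $n+a$. By Proposition 3.1 they give identities of polynomials
$$(b_1-b_2)\Gamma_0-(x_1-x_2)\Gamma_1=\mu_1x_1h_1+\mu_2x_2h_2, \eqno(4.3)$$
$$(b_1-b_2)\Gamma_1-(x_1-x_2)\Gamma_2=\varphi_1x_1h_1+\varphi_2x_2h_2+\mu_3g_1+\mu_4g_2. \eqno(4.4)$$
The $\mu_i$ are rational numbers. The $\varphi_i$ have degree $a-2$, so they involve only $x_1$ and $x_2$.

Putting $x_1=x_2=b_2=0$ in (4.4) shows that $\mu_3$ is the coefficient of $b_1^m$ in $\Gamma_1$. Since $\zeta$ is the fiber integral of ${\rm ev}^*b$, this coefficient is $\pm\GW_A([M],[{\rm pt}],b)$. Thus $\mu_3\ne0$ by Lemma 4.2.

Now differentiate (4.3) in $x_1$ and (4.4) in $b_1$, and put $x_1=x_2=x$, $b_1=b_2=b$. We get
$$-\mu_1\,\partial_x(xh)=\Gamma_1(x,b,x,b)=\mu_3\,\partial_bg+\mu_5\,x^j\partial_bh$$
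for some $\mu_5\in\Q$. The coefficients of $b^m$ give $\mu_1=-\mu_3$. Dividing by $\mu_3$ proves (4.2).
\end{proof}

We now solve (4.2). Put $C_i=\binom{m+1}i$. By (3.5) and (3.8),
\begin{align*}
h&=C_1b^m+C_3\kappa\,x^jb^{m-1}+\Big(\tfrac14C_3\beta+C_5\kappa^2\Big)x^{2j}b^{m-2}+\cdots,\\
g&=b^{m+1}+C_2\kappa\,x^jb^m+\Big(\tfrac14C_2\beta+C_4\kappa^2\Big)x^{2j}b^{m-1}+\cdots .
\end{align*}
The coefficients of $x^j$ and $x^{2j}$ in (4.2) give
$$\mu=\Big(\frac{(j+1)(m-1)}6-\frac m2\Big)\kappa,$$
$$(2j+1)\Big(\tfrac14C_3\beta+C_5\kappa^2\Big)-(m-1)\Big(\tfrac14C_2\beta+C_4\kappa^2\Big)=(m-1)C_3\,\mu\kappa. \eqno(4.5)$$
There are two cases.

(i) Let $a=4$. Then $\mu=-\kappa/2$. Since
$$(m-1)C_2=3C_3,\qquad 4C_4=(m-2)C_3,\qquad 5C_5=(m-3)C_4,$$
equation (4.5) reduces to $\beta=-\kappa^2$. If $\kappa=0$, then $\theta=0$ and $b^mh$ is a multiple of $g=b^{m+1}$. This contradicts (3.9), so $\kappa\neq0$.

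The class $e=b-\kappa x^2/2$ is integral, by (3.6). In the ring $H^*(X)[z]/(z^2-\theta)$ put $U_\pm=b\pm xz$ and $y_\pm=z\pm\kappa x/2$. Then
$$U_\pm^{m+1}=0,\qquad y_\pm^2=\kappa U_\pm,\qquad y_+y_-=\kappa e,\qquad y_+^3+y_-^3=2\kappa z(\kappa x^2+e).$$
It follows that $(y_+y_-)^{2m-1}(y_+^3+y_-^3)=0$. Hence $e^{2m}=-\kappa x^2e^{2m-1}$ in $H^*(X)$. On the other hand, $h=\sum_iU_+^iU_-^{m-i}$ and $xh=0$, so
$$b^mh=U_+^mh=(U_+U_-)^m=e^{2m}.$$
By (3.9), $\kappa\int_Xx^2e^{2m-1}=\pm1$. The integral is an integer. Therefore $\kappa=\pm1$ and $\beta=-1$.

(ii) Let $a=8$ and $m=2$. Then $\mu=-\kappa/6$, and (4.5) gives $\kappa^2=-9\beta$. Here $h=3b^2+x^2\theta$ and $g=b^3+3bx^2\theta$. In $H^*(X)$ we obtain $bh=-8bx^2\theta=\frac83b^3$, and so $xb^3=0$. Hence $b^2h=-2\beta x^8b^2$, and (3.9) becomes
$$2\beta\int_Xx^8b^2=\pm1 .$$
If $\beta$ were even, then $b$ would be integral by (3.6), which is impossible. So $\beta$ is odd. As $2b$ is integral, $\beta$ divides $2$. Therefore $\beta=-1$ and $\kappa=\pm3$.

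In case (i), equation (3.7) reads $p_1(N)=\pm4b-x^2$. Its pull-back to $Y$ is $\pm4u$, which proves Theorem 2.1.

In both cases, replacing $u$ by $-u$ if necessary, we may assume that $\kappa>0$. Then $g$ and $h$ depend only on the model. At a common complex zero of $g$ and $xh$, equation (3.8) gives $b=x^2\theta=0$, and so $x=0$. Hence $\Q[x,b]/(xh,g)$ is a complete intersection, and its part of degree $2n$ is one-dimensional. By (3.9) this part is spanned by $b^mh$. So the positive number $\int_Xx^n$ depends only on the model. The model is itself a Zoll manifold, and Theorem 1.3 follows from (3.1).

\section{A proof of Theorem 2.2}

In this section $a=4$. For a Blaschke manifold, the directions at $p$ fiber over the cut locus of $p$ in $3$-spheres, and this fibration relates $TM$ to $N$. We replace it by a bundle of path spaces. That bundle is not linear, but its higher torsion can play the role of the first Pontrjagin class.

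Let $W\to B$ be a smooth bundle of compact orientable manifolds, possibly with boundary or corners, over a compact simply connected base. Let $\tau(W)\in H^4(B;\R)$ be its higher Franz--Reidemeister torsion, divided by $\zeta(3)/2$. We need only the following properties, which are proved in \cite{I}.

\begin{itemize}
\item[(T1)] The class $\tau$ is natural under pull-back and invariant under fiberwise diffeomorphisms.
\item[(T2)] If $W_1$ and $W_2$ are glued along a codimension zero subbundle of their vertical boundaries, then $\tau(W_1\cup W_2)=\tau(W_1)+\tau(W_2)-\tau(W_1\cap W_2)$.
\item[(T3)] If $W'\to W$ is an oriented linear disk bundle, then $\tau(W')=\tau(W)$.
\item[(T4)] If $V\to B$ is an oriented vector bundle of rank $k$, then
$$\tau(W\times_BS(V))=\chi(S^{k-1})\,\tau(W)+(-1)^k\chi(W)\,p_1(V),$$
where $\chi(W)$ is the Euler number of the fiber. In particular, $\tau(S(V))=(-1)^kp_1(V)$.
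\end{itemize}

Consequently, attaching $W\times_BD(V)\times_BD(V')$ to a bundle along $W\times_BS(V)\times_BD(V')$ changes the torsion by
$$(-1)^k\big(\tau(W)-\chi(W)\,p_1(V)\big). \eqno(5.1)$$

We use the finite dimensional model of the path space \cite[\S16]{Mi}. For a large integer $K$ and points $q_0,\dots,q_K$ of $M$, put $E=K\sum_i d(q_{i-1},q_i)^2$. This function is smooth on $\{E<2\}$. With the end points fixed, its critical points are the geodesics, with their usual index and nullity. Define
$$W(p,q)=\{(q_0,\dots,q_K)\ :\ q_0=p,\ q_K=q,\ E\le1\}.$$
Every geodesic of length $1$ is closed. So for $p\ne q$ the value $1$ is regular, and the manifolds $W(p,q)$ form a smooth bundle $W$ over $M\times M\setminus\Delta$, where $\Delta$ is the diagonal. This base is simply connected and retracts onto a compact submanifold. Its fourth cohomology has as a basis the pull-backs $u_1,u_2$ of $u$. Reversal of paths identifies $W(p,q)$ with $W(q,p)$. Hence there is a real number $\sigma$ with
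$$\tau(W)=\sigma\,(u_1+u_2). \eqno(5.2)$$

We first compute $\tau(W)$ near the diagonal. The closed geodesics are simple. So if $\varepsilon>0$ is small and $0<d(p,q)\le 4\varepsilon$, exactly two geodesics of length at most $1$ join $p$ to $q$, namely the two arcs of one closed geodesic. Both are nondegenerate. The short arc has index $0$ and the long arc has index $3$. In particular,
$$\chi(W)=0. \eqno(5.3)$$
The negative space of the long arc, extended by zero, is a maximal negative subspace of the index form of the closed geodesic. So over $\{d(p,q)=\varepsilon\}\cong Y$, the bundle $W$ consists of a $0$-handle and a $3$-handle whose core bundle is $N$. Applying (5.1) with one-point fibers gives $\tau(W)|_Y=p_1(N)$. By (5.2),
$$p_1(N)=2\sigma u. \eqno(5.4)$$

Next, let $S\subset M$ be an embedded $4$-sphere representing a generator of $H_4(M;\Z)$. For $p\in S$ let $C_p$ be the complement in $M$ of the open $\varepsilon$-ball around $p$, and put
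$$\mathcal X(p)=\bigcup_{q\in C_p}W(p,q).$$
These manifolds form a bundle $\mathcal X\to S$. We compute its torsion in two ways.

\begin{lem}
\emph{One has $\tau(\mathcal X)=p_1(M)|_S$.}
\end{lem}

\begin{proof}
Let $\delta=d(p,q_K)$. The boundary of $\mathcal X(p)$ has the two faces $\{E=1\}$ and $\{\delta=\varepsilon\}$. On $\{E\le16\varepsilon^2\}$, the Morse lemma with parameters gives $E=\delta^2+|w|^2$. Here $w$ lies in a vector bundle over the space of end points. On this region consider the vertical vector field
$$Z_0=-(\delta-2\varepsilon)\,\partial_\delta-w\,\partial_w .$$
It satisfies $Z_0\delta>0$ where $\delta=\varepsilon$. It also satisfies $Z_0E=-2E+4\varepsilon\delta<0$ where $E>4\varepsilon^2$.

Since the end point $q_K$ is free, $E$ has no critical point on $\mathcal X(p)$. At a point of the face $\{\delta=\varepsilon\}$, there is a vector which decreases $E$ and increases $\delta$, unless $dE$ is a positive multiple of $d\delta$. In that case the path is a geodesic from $p$ which crosses the $\varepsilon$-sphere outwards at its end point. It must then be the short arc, and $E=\varepsilon^2$.

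A partition of unity now gives a vertical field $Z$ on $\mathcal X$ with the following properties: it equals $Z_0$ on $\{E\le9\varepsilon^2\}$, it decreases $E$ on $\{E\ge9\varepsilon^2\}$, and it points strictly inwards along both faces. Every trajectory of $Z$ converges to $\{\delta=2\varepsilon,\ w=0\}$, which is a copy of the sphere bundle $S(TM)|_S$. After the corners are rounded, the flow identifies $\mathcal X$ with the normal disk bundle of this sphere bundle. The lemma follows from (T3) and (T4), since $n$ is even.
\end{proof}

\begin{lem}
\emph{One has $\tau(\mathcal X)=(m-1)\,\sigma u|_S$.}
\end{lem}

\begin{proof}
Choose a function on $M$ which has a Morse--Bott maximum along $S$, and whose other critical points $o_i$ are nondegenerate, with distinct values. If $k_i$ is the index of $o_i$, then
$$\sum_i(-1)^{k_i}=\chi(M)-\chi(S)=m-1 .$$
Identify $S$ with the unit sphere of $\R^5$. For $p\in S$, perturb the function near $S$ by a small multiple of the height function $\langle p,\cdot\rangle$. We obtain a family of Morse functions on $M$, parametrized by $S$. Their critical points are the $o_i$, the antipode $-p\in S$ of index $n-4$, and the maximum $p$.

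After a fiberwise isotopy, $C_p$ is a sublevel set containing all critical points except $p$. So the family $C_p$ has a fiberwise handle decomposition, with handles centered at the sections $p\mapsto o_i$ and $p\mapsto-p$. Over each handle, $W$ is pulled back from its center. By (5.1) and (5.3),
$$\tau(\mathcal X)=\sum_i(-1)^{k_i}\,(p\mapsto(p,o_i))^*\tau(W)+(p\mapsto(p,-p))^*\tau(W).$$
By (5.2), each pull-back in the sum is $\sigma u|_S$. The last term vanishes, because the antipodal map of $S^4$ has degree $-1$.
\end{proof}

Restriction from $H^4(M;\R)$ to $H^4(S;\R)$ is an isomorphism. So Lemmas 5.1 and 5.2 give $p_1(M)=(m-1)\sigma u$. Comparing with (5.4), we obtain Theorem 2.2. This finishes the proof of Theorems 1.1 and 1.2 and of Corollary 1.1.

\end{document}
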